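\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\cK{\mathcal K}
\newcommand\cN{\mathcal N}
\newcommand\cQ{\mathcal Q}
\newcommand\cS{\mathcal S}
\newcommand\lN{\lesssim_N}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Self-similar gauge estimates, and stability of large-amplitude contact waves in heat-conducting gas flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theory of time-asymptotic stability of Riemann solutions for the Navier--Stokes--Fourier equations on the line assumes that the contact discontinuity is weak. Smallness serves to absorb an indefinite term in the entropy estimate. This term is critical for the diffusive scaling, so it does not become small as the wave spreads. Here we remove the assumption, by adapting the gauge method of Rodrigues and Zumbrun from periodic to self-similar profiles. For every ideal polytropic gas, we prove asymptotic stability of the superposition of a contact wave of any strength with rarefactions of any strength or with weak shocks. The perturbation may be arbitrarily large in $H^1$, provided that, in terms of its size, the initial waves are sufficiently spread out and the shocks sufficiently weak.
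\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

In a Lagrangian mass coordinate $x\in\R$, the Navier--Stokes--Fourier equations of an ideal polytropic gas read
\be\label{NS}
\begin{aligned}
v_t-u_x&=0,\\
u_t+p_x&=\mu(u_x/v)_x,\\
c_v\theta_t+pu_x&=\cQ:=\kappa(\theta_x/v)_x+\mu u_x^2/v .
\end{aligned}
\ee
The unknown $Z=(v,u,\theta)$ consists of specific volume, velocity and temperature. The pressure is $p=\theta/v$ and the entropy is $s=c_v\log\theta+\log v$. The viscosity $\mu$ and conductivity $\kappa$ are positive constants, $\gamma>1$ is the adiabatic exponent, $c_v=1/(\gamma-1)$ and $c_p=c_v+1$.

A solution with limits $z_\pm$ at $\pm\infty$ is expected to approach a viscous version of the corresponding Riemann solution of the Euler equations. Away from vacuum, the latter has four constant states
\be\label{states}
z_-,\qquad z_-^*=(v_-^*,u_*,\theta_-^*),\qquad z_+^*=(v_+^*,u_*,\theta_+^*),\qquad z_+ .
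\ee
Each outer pair is joined by a shock or a rarefaction. The middle states have a common pressure $p_*$ and are separated by a \emph{contact discontinuity}. Heat conduction smears it into a self-similar layer of width $\sqrt t$, the \emph{viscous contact wave}.

Stability of weak contact waves was proved by Xin and Liu--Xin for artificial viscosity \cite{X,LX}, and by Huang, Matsumura, Xin and Yang for \eqref{NS} \cite{HMX,HXY}. Huang, Li and Matsumura added weak rarefactions \cite{HLM}. Kang, Vasseur and Wang then treated the generic pattern of shock, contact and rarefaction, with all waves and perturbations small \cite{KVW}. Large perturbations were considered for $\gamma$ near $1$ in \cite{Ho}. For all $\gamma$ they were reached by Huang and Wang \cite{HW}, building on \cite{J,LL}, for shock-free patterns whose total strength is small in terms of the perturbation.

Less is known about strong waves. Strong rarefactions are stable when no contact is present \cite{NYZ}. For a strong contact, Ma justified the zero-dissipation limit on bounded time intervals \cite{Ma}, and stability results for specially prepared profiles on a half-line are given in \cite{ZZZ}. The whole-line stability theorems listed above all require
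\be\label{small}
|\theta_+^*-\theta_-^*|\ll1 .
\ee
This excludes the temperature ratios met in an ordinary shock tube.

\medskip

Condition \eqref{small} enters as follows. Let $W$ be the perturbation and $\tau$ the age of the contact layer. The relative entropy $E$ and its dissipation $D$ obey, up to harmless terms,
\be\label{critical}
E'+D\ \le\ C\int\frac{|W|^2}{\tau+x^2}\,dx ,
\ee
where $C$ grows with the temperature jump. A Hardy-type inequality \cite{HLM} bounds the time integral of the right side by the dissipation, with a constant of order one. The argument therefore closes only if $C$ is small. Starting from a wide layer does not help, since both sides scale in the same way. Gronwall's inequality gives only growth like a large power of $\tau$.

Rodrigues and Zumbrun met a comparable obstruction for large roll waves \cite{RZ}. They inserted in the energy a \emph{gauge}, a weight solving an ODE along the profile, whose commutator with the equation cancels the bad part of a coefficient. The amplitude then affects only the size of the gauge, and all that must be checked is that the gauge is bounded above and below. In their setting this follows from the fact that the bad coefficient is a perfect derivative.

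We show here that bounded gauges exist for every contact wave, and deduce that \emph{\eqref{small} can be dropped}. Theorem~\ref{main} gives asymptotic stability of \emph{every vacuum-free Riemann pattern whose shocks, if any, are weak}, for all $\gamma>1$. The contact and the rarefactions have arbitrary strength, and the perturbation has any prescribed size $M$ in $H^1$. The initial age of the waves must be large, and the shocks weak, depending on $M$ and on the states. To our knowledge the result is new even for small perturbations of a single strong contact wave on the line.

\medskip

Section~\ref{s:prelim} describes the profiles. In Section~\ref{s:linear} we construct two gauges in the linear setting, one for the thermal mode and one for the acoustic modes. The first is a form of the general relative entropy of \cite{MMP}, and the second is related to Goodman's transversal weights \cite{G}. In Section~\ref{s:appl} we apply them to the nonlinear problem. The thermal gauge is applied only to low frequencies, which are nearly linear however large the perturbation is. Pointwise bounds come from a third gauge, which is the representation formula of \cite{KS,J}. Section~\ref{s:shock} supplies the one additional inequality needed for shocks, by the method of weighted contraction with shifts \cite{KV,KVW}. Section~\ref{s:disc} discusses what remains open.

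\section{Preliminary observations}\label{s:prelim}

Fix a compact set $\cK\subset\{v>0,\ \theta>0\}$ and a Riemann solution whose states \eqref{states} lie in $\cK$. Constants $c,C>0$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $\cK,\gamma,\mu,\kappa$ unless indicated otherwise. The norm of $L^2(\R)$ is $\|\cdot\|$. Given $t_0\ge1$, set
\[
\tau=t+t_0,\qquad y=x/\sqrt\tau,\qquad \omega=(\tau+x^2)^{-1}.
\]

\emph{The contact wave.} Let $a=\kappa p_*/c_p$. For any positive $\theta_\pm^*$ there is a monotone solution \cite{DP} of
\be\label{profile}
a(\log\vartheta)''+\tfrac y2\vartheta'=0,\qquad \vartheta(\pm\infty)=\theta^*_\pm .
\ee
Since $(\log\vartheta)'$ is a multiple of $\exp(-\frac1{2a}\int_0^yr\vartheta(r)dr)$, all derivatives of $\vartheta$ are $O(e^{-cy^2})$. Define $Z^c=(V^c,U^c,\Theta^c)$ by
\[
\Theta^c=\vartheta(y),\qquad \ell=\log\Theta^c,\qquad V^c=\Theta^c/p_*,\qquad U^c=u_*+(\kappa/c_p)\ell_x .
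\]
Then $\Theta^c_t=a\ell_{xx}$. The profile $Z^c$ solves the first equation of \eqref{NS} exactly, and the other two up to $O(\tau^{-3/2}e^{-cy^2})$.

\emph{Rarefactions.} Index the outer waves by $i=\pm$. If wave $i$ is a rarefaction with edge speeds $w_l\le w_r$, let $w(x,\tau)$ solve
\[
w_\tau+ww_x=0,\qquad w(x,0)=\tfrac12(w_l+w_r)+\tfrac12(w_r-w_l)\tanh x .
\]
As in \cite{MN}, let $Z^i=(V^i,U^i,\Theta^i)$ be the state on the rarefaction curve with characteristic speed $w$. It solves the Euler equations, and $U^i_x\ge0$. By the method of characteristics,
\[
\|Z^i_x\|_{L^1}\lesssim1,\qquad \|Z^i_x\|_\infty+\|Z^i_{xx}\|_{L^1\cap L^\infty}\lesssim\tau^{-1},
\]
and $Z^i$ approaches its end states, with two derivatives, exponentially in the distance to the fan $[w_l\tau,w_r\tau]$.

\emph{Shocks.} Put
\[
\lambda_\pm=\pm\sqrt{\gamma p_*/v^*_\pm},\qquad r_i=\Big(-\frac1{\lambda_i},\,1,\,\frac{p_*}{c_v\lambda_i}\Big),\qquad
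\beta_i=\frac{\gamma+1}{2v_i^*},\qquad 2\nu_i=\frac1{v_i^*}\Big(\mu+\frac{\kappa}{c_vc_p}\Big).
\]
Suppose wave $i$ is a shock across which $u$ drops from $u_l$ to $u_r$, and $\delta_i=u_l-u_r$ is small. Then \eqref{NS} has a traveling wave $Z^i$ joining its end states, with speed $c_i=\lambda_i+O(\delta_i)$, and
\be\label{shock1}
\varrho_i:=-U^i_x>0,\qquad Z^i_x=U^i_x\,(r_i+O(\delta_i)),\qquad |Z^i_{xx}|\lesssim\delta_i\varrho_i ;
\ee
see \cite{Gi,KM,KVW}. Integrating the profile equations once and eliminating the undifferentiated temperature gives
\[
\mu U^i_x+\frac{\kappa\,\Theta^i_x}{c_ic_vV^i}=\frac{\gamma+1}2(U^i-u_l)(U^i-u_r).
\]
Hence $y_i=(u_l-U^i)/\delta_i$ satisfies
\be\label{shock2}
\partial_xy_i=\frac{\varrho_i}{\delta_i}=\frac{\beta_i\delta_i}{2\nu_i}\,(1+O(\delta_i))\,y_i(1-y_i).
\ee
We place the center $y_i=\frac12$ at $x=c_i\tau+X_i(t)$. At distance $d$ from the center, $\varrho_i\lesssim\delta_i^2e^{-c\delta_id}$.

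\emph{The composite wave.} Set
\be\label{composite}
\bar Z=(V,U,\Theta)=Z^c+(Z^--z_-^*)+(Z^+-z_+^*),\qquad W=(\phi,\psi,\zeta)=Z-\bar Z .
\ee
We write $P,S,\bar\cQ$ for $p,s,\cQ$ evaluated on $\bar Z$, and $\pi=p-P$, $\sigma=s-S$. The shifts solve the ODE
\be\label{shift}
\dot X_i=\beta_i\bar\psi_i,\qquad X_i(0)=0,\qquad\text{where}\quad \bar\psi_i=\delta_i^{-1}\int\varrho_i\psi\,dx .
\ee
Its right side is locally Lipschitz in the shifts. Sums over $i$ always run over the shocks. Let $\delta=\max\delta_i$, with $\delta=0$ if there is no shock, and put
\[
\eps=t_0^{-1/8}+\delta^{1/4},\qquad \varrho=\sum_i\varrho_i,\qquad \Omega=\omega+\varrho,\qquad J=\sum_i|\dot X_i|\varrho_i,\qquad Y=|W_x|+\Omega^{1/2}|W| .
\]
Note that $\Omega\lesssim\eps^8$. A reader interested only in contacts and rarefactions may set $\varrho=J=0$.

We work with solutions such that $W\in C([0,T];H^1)$ and $(\psi,\zeta)\in L^2(0,T;H^2)$, and whose data satisfy
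\be\label{data}
\|W(0)\|_{H^1}\le M,\qquad v(\cdot,0),\ \theta(\cdot,0)\ge M^{-1}.
\ee
All estimates below are derived under the a priori hypothesis
\be\label{HN}\tag{H$_N$}
N^{-1}\le v,\theta\le N,\qquad \sup_{[0,T]}\|W\|_{H^1}\le N,\qquad \int_0^T\|Y\|^2dt\le N,
\ee
for $\eps\le\eps_0(N)$. Dependence of a constant on $N$ is always shown by a subscript, and no constant depends on $T$, $t_0$ or $\delta$. By the Cauchy--Schwarz inequality, for any function $\xi$,
\be\label{Jbound}
|\dot X_i|\lN\delta_i^{1/2},\qquad \|J\|\lesssim\delta\|\varrho^{1/2}\psi\|,\qquad \int J|\xi|\lesssim\|\varrho^{1/2}\psi\|\,\|\varrho^{1/2}\xi\| .
\ee

Choose $c_0\le1$ such that all speeds of the outer waves exceed $4c_0$ in modulus. For small $\eps$ we have $|\dot X_i|\le c_0$. Assign to the three waves the zones
\[
I_c=\{|x|\le c_0\tau\},\qquad I_\pm=\{\pm x>c_0\tau\}.
\]
Outside its own zone, each wave is within $O((\tau+|x|)^{-1})$ of the relevant middle state, and its first two derivatives are $O((\tau+|x|)^{-2})$. For shocks this is uniform in $\delta_i$, because $\delta_i^ke^{-c\delta_id}\lesssim d^{-k}$. So in each zone $\bar Z$ equals the corresponding wave up to such errors. In particular $V,\Theta\ge c$.

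Let $\partial_t^\circ$ be the time derivative with the shifts frozen, so that $\bar Z_t=\partial_t^\circ\bar Z-\sum_i\dot X_iZ^i_x$. Then $\partial_t^\circ V=U_x$. Define residuals by
\[
\partial^\circ_tU+P_x=\mu(U_x/V)_x+R_1,\qquad \Theta\,\partial_t^\circ S=c_v\partial_t^\circ\Theta+PU_x=\bar\cQ+R_2 .
\]
In the zone of a wave $Z^j$, they differ from the residuals of $Z^j$ by
\[
O\big(\tau^{-1}(|Z^j_x|+|Z^j_{xx}|)+(\tau+|x|)^{-2}\big).
\]
Also, entropy is constant along a rarefaction and has derivative $O(\delta_i\varrho_i)$ along a shock. Inspecting each zone, we obtain the following bounds.

\begin{lemma}\label{l:profile}
Let $R=|R_1|+|R_2|+(\tau+|x|)^{-2}$ and $m=V^c/V$. Then $\|R\|_{L^1\cap L^\infty}\lesssim\tau^{-1}$, and
\begin{gather*}
|\bar Z_x|\lesssim\tau^{1/2}\omega+\tau^{-1}+\varrho,\qquad |\bar Z_x|^2+|\partial_t^\circ S|\lesssim\omega+\delta\varrho,\qquad U_x\ge-\varrho-C\omega,\\
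|U_x|+|\bar Z_t|+|\bar Z_{xx}|+|\Theta_x/\Theta-\ell_x|+|m_x|+|m-1|\,\omega^{1/2}\lesssim\tau^{-1}+\varrho .
\end{gather*}
\end{lemma}

Finally, we record which errors are negligible. Under \eqref{HN} we have $\|W\|_\infty^2\lN\|Y\|\lN1$. Set
\[
\cN_0=\tau^{-1}\|Y\|^{1/2}+\tau^{-1/2}\|Y\|^{3/2}+\tau^{-3/2},\qquad \cN=\cN_0+\eps\|Y\|^2 .
\]
H\"older's inequality in time gives
\be\label{negl}
\int_0^T\cN_0\,dt\lN t_0^{-1/4}\le\eps^2,\qquad \int_0^T\cN\,dt\lN\eps .
\ee
Since $\int\varrho_i|W|^3\le\|W\|_\infty^2\delta_i^{1/2}\|\varrho_i^{1/2}W\|$, we also have
\be\label{cubic}
\tau^{-1}(\|W\|_\infty+\|Y\|)+\int\omega|W|^3+\sum_i\delta_i^{-1/4}\int\varrho_i|W|^3\ \lN\ \cN .
\ee
Thus \emph{cubic terms localized on the waves are negligible even when $W$ is large}. The difficulty lies in the quadratic terms.

\section{Linear gauge estimates}\label{s:linear}

At constant pressure, a small perturbation of the contact wave obeys the linearization of $\Theta_t=a(\log\Theta)_{xx}$, namely $z_t=a(z/\Theta^c)_{xx}$. Take a positive gauge $k$, and set $h=\Theta^ck$ and $H=z/h$. Then
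\be\label{model}
\frac{d}{dt}\int\frac{z^2}{2h}=-a\int kH_x^2-\frac12\int(h_t-ak_{xx})H^2 .
\ee
The physical entropy corresponds to $k=1$. In that case the last coefficient is $\Theta^c_t$, which changes sign. We look instead for $k=k(y)$ making this coefficient positive. For such $k$,
\[
h_t-ak_{xx}=-\tau^{-1}\mathcal Ak,\qquad \mathcal Ak:=ak''+\tfrac y2(\vartheta k)' .
\]

The key fact is that $\mathcal A$ has a positive null function. Equation \eqref{profile} is invariant under $\vartheta\mapsto\alpha\vartheta(\sqrt\alpha\,y)$, apart from its end values. Differentiating at $\alpha=1$ gives
\[
\mathcal Ak_0=0,\qquad k_0=1+\tfrac y2(\log\vartheta)' .
\]
On the half-line where $y\vartheta'\ge0$, we have $k_0\ge1$. On the other half-line, the zeroth-order coefficient $y\vartheta'/2$ of $\mathcal A$ is nonpositive and $k_0=1$ at both ends. The strong maximum principle gives $k_0>0$ there. The profiles with end states in $\cK$ form a compact family in $C^1_{loc}$ with uniform Gaussian tails, so $k_0\ge c$.

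Now put $k=k_0j$. Then
\[
\mathcal Ak=ak_0(j''+qj'),\qquad q=2k_0'/k_0+y\vartheta/(2a).
\]
We choose
\[
j'(y)=-\int_0^y\exp\Big(-\int_r^yq\Big)\frac{dr}{1+r^2},\qquad\text{so that}\qquad j''+qj'=-\frac1{1+y^2}.
\]
We have $c|y|-C\le q\operatorname{sgn}y\le C(1+|y|)$. Splitting the integral at $y/2$ gives $|j'|\lesssim(1+|y|)^{-3}$, and then $|j''|\lesssim(1+y^2)^{-1}$. So $j$ is bounded, and we normalize it by $\inf j=1$. This proves the following lemma.

\begin{lemma}[Thermal gauge]\label{l:thermal}
For a contact wave of any strength there is $k=k(y)$ such that, with $h=\Theta^ck$,
\[
c\le k\le C,\qquad |k_x|^2+|k_{xx}|+|h_t|\lesssim\omega,\qquad h_t-ak_{xx}\ge c\,\omega .
\]
\end{lemma}

For the acoustic modes the model is $\psi_t+\pi_x=0$, $\pi_t+\lambda^2\psi_x=0$, with $\lambda^2=\gamma P/V$. Here we put the gauge in a cross term:
\be\label{model2}
\frac d{dt}\int\Gamma\psi\pi=\int\Big(\tfrac12\Gamma_x\pi^2+\tfrac12(\lambda^2\Gamma)_x\psi^2+\Gamma_t\psi\pi\Big).
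\ee
The bad coefficient is $(\lambda^2)_x$. By Lemma~\ref{l:profile}, its contact part is bounded by a multiple of the perfect derivative $\tau^{1/2}\omega=\partial_x\arctan y$. Take
\[
\Gamma=\tau^{-1/2}\exp(L\arctan y),\qquad\text{so that}\qquad\Gamma_x=L\tau^{1/2}\omega\,\Gamma .
\]
Choosing $L$ large gives the second lemma.

\begin{lemma}[Acoustic gauge]\label{l:acoustic}
There is $\Gamma$ with $|\Gamma|\lesssim\tau^{-1/2}$, $|\Gamma_t|\lesssim\tau^{-3/2}$, and
\[
c\,\omega\le\Gamma_x\le C\omega,\qquad(\lambda^2\Gamma)_x\ge c\,\omega-C\tau^{-1/2}(\tau^{-1}+\varrho).
\]
\end{lemma}

\section{Applications}\label{s:appl}

We first bound the right side of \eqref{critical} directly in terms of the data, so that it need not be absorbed in the dissipation. We then improve \eqref{HN}.

\subsection{Acoustic estimate}\label{s:ac}

We have $p_t+\gamma pu_x/v=\cQ/(c_vv)$ and
\[
\cQ/v=\kappa(\theta_x/v^2)_x+\kappa\theta_xv_x/v^3+\mu u_x^2/v^2 .
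\]
Subtracting the equations for $\bar Z$ from those for $Z$ gives
\be\label{ac}
\psi_t+\pi_x=\partial_xF_1+G_1,\qquad \pi_t+\lambda^2\psi_x=\partial_xF_2+G_2,
\ee
where $|F_1|+|F_2|\lN Y$, $|G_1|\lesssim R+J$, and
\[
|G_2|\lN Y^2+\Omega^{1/2}Y+|W||W_x|+(\tau^{-1}+\varrho)|W|+R+J .
\]
Repeat the computation \eqref{model2}, integrating the terms $\partial_xF_j$ by parts. We have $|(\Gamma\psi)_x|+|(\Gamma\pi)_x|\lN\tau^{-1/2}Y$. Lemma~\ref{l:acoustic} and \eqref{Jbound} therefore yield
\[
c\int\omega(\psi^2+\pi^2)-\frac d{dt}\int\Gamma\psi\pi\ \le\ C_N\tau^{-1/2}\big(\|Y\|^2+\|W\|_\infty\|Y\|+\tau^{-1}\big)\ \le\ C_N\cN_0 .
\]
Since $|\int\Gamma\psi\pi|\lN t_0^{-1/2}$, integration in time gives
\be\label{acest}
\int_0^T\!\!\int\omega(\psi^2+\pi^2)\ \lN\ \eps^2 .
\ee

\subsection{Low-frequency thermal estimate}\label{s:th}

Let $f=\log(\theta/\Theta)$, $g=\log(v/V)$ and $\varpi=f-g=\log(p/P)$. Then $c_pf=\sigma+\varpi$. The entropy satisfies
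\[
s_t=\kappa\Big(\frac{\theta_x}{v\theta}\Big)_x+\frac{\kappa\theta_x^2}{v\theta^2}+\frac{\mu u_x^2}{v\theta}.
\]
Write $\theta_x/\theta=f_x+\Theta_x/\Theta$ and $1/v=e^{-g}/V$. By Lemma~\ref{l:profile},
\begin{align*}
\frac{\theta_x}{v\theta}-\frac{\Theta_x}{V\Theta}&=\frac{f_x-g\ell_x}V+O_N\big(|W|Y+(\tau^{-1}+\varrho)|W|\big),\\
\frac{\theta_x^2}{v\theta^2}-\frac{\Theta_x^2}{V\Theta^2}&=\frac{2\ell_xf_x-g\ell_x^2}V+O_N\big(Y^2+(\tau^{-1}+\varrho)Y\big).
\end{align*}
The difference of the viscous terms is bounded like the last remainder. The shifts contribute $O(\eps J+R)$ to $\sigma_t$, because $ds(z_i^*)r_i=0$.

Multiply by $\Theta^c$, noting that $\kappa\Theta^c/V=c_pam$. The linear terms become
\[
c_pa\big[(m(f_x-g\ell_x))_x+m\ell_xf_x\big]
=a\big(m(\sigma_x+\varpi_x+c_p\ell_x\varpi)\big)_x-a(m\ell_x)_x(\sigma+\varpi).
\]
In the equation for $z:=\Theta^c\sigma$, the term $-a(m\ell_x)_x\sigma$ cancels with $\Theta^c_t\sigma=a\ell_{xx}\sigma$, up to $O_N((\tau^{-1}+\varrho)Y)$. Also $\varpi_x=\pi_x/P+O_N(|W|Y+|\bar Z_x||\pi|)$. With $b=am/P$, we arrive at
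\be\label{zeq}
z_t=a(m\sigma_x)_x+(b\pi_x)_x+\partial_xF+G,
\ee
where
\[
|F|\lN|W|Y+(\tau^{-1}+\varrho)|W|+\omega^{1/2}|\pi|,\qquad
|G|\lN Y^2+(\tau^{-1}+\varrho)Y+\omega|\pi|+\eps J+R .
\]

The quadratic terms here are not small, but their low-frequency parts are. Let $K$ be convolution with $\eps^2\rho(\eps^2x)$, where $\rho$ is a smooth even probability density supported in $[-1,1]$. Put $\tn{\xi}=\|\xi_x\|+\|\Omega^{1/2}\xi\|$. The weight $\Omega$ changes by a bounded factor over distances $\eps^{-2}$, so $K$ is bounded for $\tn{\cdot}$. Moreover $K$ has norm $O(\eps)$ from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$, and $\partial_xK$ has norm $O(\eps^2)$ on $L^2$. Define
\[
\chi=Kz,\qquad H=\chi/h,\qquad \xi=KH .
\]
The properties of $K$, together with \eqref{zeq} for the last bound, give
\be\label{xi}
\begin{gathered}
\|\xi\|\lN1,\qquad\tn H+\tn\xi\lN\|Y\|,\qquad \|\xi\|_\infty\lN\min(\eps,\|W\|_\infty),\qquad\|\xi_x\|\lN\eps,\\
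\|\xi_x\|_\infty+\|\xi_{xx}\|\lN\eps\|Y\|,\qquad \|\xi_t\|\lN\eps\|Y\|+\tau^{-1}.
\end{gathered}
\ee
Since $K$ is symmetric,
\[
\frac d{dt}\int\frac{\chi^2}{2h}=-\frac12\int h_tH^2-a\int K(m\sigma_x)H_x-\int b\pi_x\xi_x+\int(G\xi-F\xi_x).
\]
We treat the last three integrals in turn.

First, $m\sigma_x=(m/\Theta^c)z_x-(m\ell_x/\Theta^c)z$. The two coefficients have derivatives $O(\Omega^{1/2})$ and $O(\Omega)$, respectively. Commuting them with $K$ gives
\[
\|K(m\sigma_x)-m(kH)_x\|\lesssim\eps^{-2}\|\Omega\|_\infty^{1/2}\,\tn z\lN\eps^2\|Y\| .
\]
As in \eqref{model}, $-a\int m(kH)_xH_x\le\frac a2\int(mk_x)_xH^2$. Furthermore $(mk_x)_x=k_{xx}+O(\tau^{-1/2}(\tau^{-1}+\varrho))$. Lemma~\ref{l:thermal} now gives
\[
-\frac12\int h_tH^2-a\int K(m\sigma_x)H_x\ \le\ -c\int\omega\chi^2+C_N\cN .
\]

Second, the linear coupling to the pressure is nearly a time derivative. By \eqref{ac},
\[
-\int b\pi_x\xi_x=\frac d{dt}\int b\psi\xi_x+\int\Big((b\psi)_x\xi_t-b_t\psi\xi_x+F_1(b\xi_x)_x-bG_1\xi_x\Big).
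\]
We have $|b_t|\lesssim\tau^{-1}+\varrho$ and $|b_x|\lesssim\Omega^{1/2}$. By \eqref{xi} and \eqref{Jbound}, the last integral is $O_N(\eps\|Y\|^2+\tau^{-1}\|Y\|)=O_N(\cN)$. Also $|\int b\psi\xi_x|\lN\eps$.

Third, \eqref{xi} gives $\int(|W|Y|\xi_x|+Y^2|\xi|)\lN\eps\|Y\|^2$ and $\int R|\xi|\lN\tau^{-1}\|W\|_\infty$. Using $\varrho\lesssim\delta\varrho^{1/2}$ and \eqref{Jbound} for the other terms, we get
\[
\Big|\int(G\xi-F\xi_x)\Big|\lN\cN+\|\omega^{1/2}\pi\|\,\|Y\| .
\]
By \eqref{acest}, the last product has time integral $O_N(\eps)$.

Altogether, $\int_0^T\!\int\omega\chi^2\le C\|z(0)\|^2+C_N\eps$. The high frequencies are harmless, since
\[
\int\omega(z-\chi)^2\lesssim t_0^{-1}\eps^{-4}\|z_x\|^2\lN\eps^4\|Y\|^2 .
\]
Finally, $(u,p,s)$ are coordinates on the state space, so $|W|^2\le C(\psi^2+\pi^2+\sigma^2)+C_N|W|^3$. With \eqref{acest} and \eqref{cubic}, this proves the estimate that replaces \eqref{small}.

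\begin{proposition}[Local decay in the contact layer]\label{p:local}
Under \eqref{data} and \eqref{HN}, for $\eps\le\eps_0(N)$,
\[
\int_0^T\!\!\int\frac{|W|^2}{\tau+x^2}\,dx\,dt\ \le\ C_M\|W(0)\|^2+C_N\eps ,
\]
where $C_M$ does not depend on $N$.
\end{proposition}

\subsection{Relative entropy estimate}\label{s:ent}

With $\Phi(r)=r-1-\log r$, let
\[
\eta=\tfrac12\psi^2+\Theta\Phi(v/V)+c_v\Theta\Phi(\theta/\Theta)=\tfrac12\psi^2+c_v\zeta+P\phi-\Theta\sigma,
\]
and put
\[
E=\int\eta,\qquad D=\int\Big(\frac{\mu\Theta\psi_x^2}{v\theta}+\frac{\kappa\Theta\zeta_x^2}{v\theta^2}\Big),\qquad \Pi=P\big[\Phi(p/P)+\gamma\Phi(v/V)\big]\ge0.
\]
Differentiate the second expression for $\eta$. Use $\theta s_t=\cQ$, and express $\partial_t^\circ P$ and $\partial_t^\circ\Theta$ through $U_x$ and $\partial_t^\circ S$. This gives the classical identity
\be\label{id}
\begin{aligned}
\eta_t+(\psi\pi)_x={}&-U_x\Pi+\Theta\,\partial_t^\circ S\,\big[c_v^{-1}\Phi(v/V)-\Phi(\Theta/\theta)\big]+\sum_i\dot X_i\Xi_i\\
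&+\mu\psi\Big(\frac{u_x}v-\frac{U_x}V\Big)_x+\frac\zeta\theta(\cQ-\bar\cQ)-\psi R_1-\frac\zeta\theta R_2,
\end{aligned}
\ee
where $\Xi_i=\psi U^i_x-\phi\,dp(\bar Z)Z^i_x+\sigma\Theta^i_x$.

Multiply by the weight $A=1+\sum_i(\operatorname{sgn}\lambda_i)\,\delta_i^{3/4}y_i$ and integrate. Note that $|A_x|\lesssim\delta^{3/4}\varrho^{1/2}$. After an integration by parts, the two diffusive terms give $-(1+O(\delta^{3/4}))D$, a term $O_N(\int|A_x||W|Y)=O_N(\cN)$, and terms bounded by
\[
\int(C+C_N|W|)\big(|\bar Z_x||W|\,|(\psi_x,\zeta_x)|+|\bar Z_x|^2|W|^2\big).
\]
By Young's inequality, these are at most $\frac1{10}D+\int|\bar Z_x|^2(C|W|^2+C_N|W|^3)$. Indeed, all coefficients are bounded independently of $N$ where $|W|$ is less than half of $\min(V,\Theta)$. The residuals contribute $O_N(\tau^{-1}\|W\|_\infty)$. Lemma~\ref{l:profile} and \eqref{cubic} therefore give
\be\label{ent}
\frac d{dt}\int A\eta+\frac45D\ \le\ C\int\omega|W|^2+\cS+C_N\cN,
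\ee
where
\be\label{S}
\cS=\int(A_t\eta+A_x\psi\pi)+\int A\varrho\,\Pi+\sum_i\dot X_i\int A\,\Xi_i .
\ee
If there is no shock, $\cS=0$. In general Lemma~\ref{l:shock}, whose proof uses only \eqref{HN} and Section~\ref{s:prelim}, gives $\cS\le\frac34D-c\int\varrho|W|^2+C_N\cN$. Integrating \eqref{ent} and applying Proposition~\ref{p:local}, we obtain the following.

\begin{proposition}[Entropy bound]\label{p:ent}
Under \eqref{data} and \eqref{HN}, for $\eps\le\eps_0(N)$,
\[
\sup_{[0,T]}E+\int_0^T\Big(D+\int\Omega|W|^2\Big)dt\ \le\ C_M\|W(0)\|^2+C_N\eps .
\]
\end{proposition}

\subsection{Nonlinear damping estimate}\label{s:damp}

In this subsection $c$ and $C$ may depend on $M$, but not on $N$. We take $\eps$ so small that each of the finitely many quantities $C_N\eps$ that occur is at most $1$. Then the left side of Proposition~\ref{p:ent} is at most $C$. On any unit interval $I$, the integrals of $v$, $\theta$, $|\log v|$, $|\log\theta|$ and $|u|$ are thus at most $C$. By Jensen's inequality, the integrals of $v$ and $p$ are at least $c$.

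\emph{Specific volume.} We follow \cite{KS,J}. The momentum equation reads $u_t=(\mu(\log v)_t-p)_x$. Integrate it from $x'$ to $x$ and average over $x'\in I$. For $x\in I$ and $\langle p\rangle=\int_Ip$, we get
\[
p-\langle p\rangle=\mu\,\partial_t(\log v-B),\qquad B=\int_I\Big(\log v(x')+\frac1\mu\int_{x'}^xu\Big)dx',\qquad|B|\le C .
\]
As in \cite{RZ}, the damping coefficient differs from its positive average by a perfect derivative. Let $\Lambda(t)=\exp(\mu^{-1}\int_0^t\langle p\rangle)$. Then
\be\label{vol}
\mu\,\partial_t(\Lambda e^{-B}v)=\Lambda e^{-B}\theta .
\ee
For $t'\le t$ we have $\Lambda(t')\le e^{-c(t-t')}\Lambda(t)$. Conversely, integrating \eqref{vol} over $I\times[t',t]$ gives $\Lambda(t)\le C\Lambda(t')+C\int_{t'}^t\Lambda$. Hence $\Lambda(t)\le C\Lambda(t')$ when $t-t'\le1$.

Since $|\Theta_x|/\theta\le C_N\eps\le1$, integration of $(\sqrt\theta)_x$ and $(\log\theta)_x$ over unit intervals gives
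\be\label{theta}
\|\theta\|_\infty+\|\log\theta\|_\infty^2\le C(1+D\|v\|_\infty).
\ee
By \eqref{vol}, $\|v(t)\|_\infty\le C+C\int_0^tD\|v\|_\infty$, so $v\le C$ by Gronwall's inequality. For $t\le1$, \eqref{vol} gives $v\ge c\,v(\cdot,0)$. For $t\ge1$, it gives $v(x,t)\ge c\int_{t-1}^t\theta(x,t')dt'$. This is at least $c$ by \eqref{theta}, because $D\le C$ on half of $[t-1,t]$. Thus $c\le v\le C$, and consequently $\|\phi\|+\|\psi\|\le C$.

\emph{Temperature from below.} Given $t$, choose $t_1\in[t-2,t-1]$ with $D(t_1)\le C$, or $t_1=0$ if $t\le2$. By \eqref{theta} or \eqref{data}, at time $t_1$ we have $c\le\theta\le C$ and $\|(\psi,\zeta)\|_{H^1}\le C$. It suffices to propagate these bounds over the window $[t_1,t]$, whose length is at most $2$. Since
\[
c_v\theta_t-\kappa(\theta_x/v)_x\ge-\theta^2/(4\mu v),
\]
comparison with a spatially constant subsolution gives $\theta\ge c$. Hence $p\ge c$ as well.

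\emph{Derivatives.} The perturbation satisfies
\be\label{pert}
\psi_t+\pi_x=\mu(\psi_x/v)_x+R_3,\qquad c_v\zeta_t+p\psi_x=\kappa(\zeta_x/v)_x+\mu\psi_x^2/v+R_4 .
\ee
By Lemma~\ref{l:profile} and \eqref{Jbound}, $\|R_3\|+\|\psi R_3\|+\|R_4\|\le C_N\eps\le1$. For $e=c_v\zeta+\psi^2/2$ we have
\[
e_t=(\kappa\zeta_x/v+\mu\psi\psi_x/v-\pi\psi)_x-P\psi_x+R_4+\psi R_3 .
\]
Test this equation with $e$, and the first equation of \eqref{pert} with $L(\psi+\psi^3)$, where $L$ is a large constant. For $\mathcal E=\int(\frac12e^2+\frac L2\psi^2+\frac L4\psi^4)$ we obtain
\[
\mathcal E'+c\big(\|\zeta_x\|^2+\|\psi_x\|^2+\|\psi\psi_x\|^2\big)\le C\big(1+\mathcal E+\|\pi\|^2+\|\pi\psi\|^2\big).
\]
Here $|\pi|\le C(|\phi|+|\zeta|)$, $\|\zeta\|^2\le C\mathcal E$, and $\|\pi\psi\|^2\le C(1+\|\zeta\|\|\zeta_x\|)$. Gronwall's inequality on $[t_1,t]$ yields
\be\label{window}
\|\zeta(t)\|^2+\int_{t_1}^t\big(\|\psi_x\|^2+\|\zeta_x\|^2+\|\theta\|_\infty^2\big)\le C .
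\ee

Recall that $g=\log(v/V)$, and let $n=\mu g_x-\psi$. Then
\be\label{n}
n_t=\pi_x+O(R+J),\qquad \pi_x=-pg_x+\zeta_x/v+O(\Omega^{1/2}|W|).
\ee
It follows that $\frac d{dt}\|n\|^2+c\|n\|^2\le C(1+\|\theta\|_\infty^2+\|\zeta_x\|^2)$. By \eqref{window}, the right side has bounded integral over every unit time interval. Hence $\|n\|\le C$, so $\|\phi_x\|+\|v_x\|\le C$ and $\int_{t_1}^t\|\pi_x\|^2\le C$.

Now test \eqref{pert} with $-\psi_{xx}$ and $-\zeta_{xx}$. We use $\|v_x\psi_x\|^2\le C\|\psi_x\|\|\psi_{xx}\|$, and the same bound for $\zeta$. This gives
\begin{align*}
\tfrac d{dt}\|\psi_x\|^2+c\|\psi_{xx}\|^2&\le C\big(1+\|\psi_x\|^2+\|\pi_x\|^2\big),\\
\tfrac d{dt}\|\zeta_x\|^2+c\|\zeta_{xx}\|^2&\le C\big(1+\|\zeta_x\|^2+\|\theta\|_\infty^2\|\psi_x\|^2+\|\psi_x\|^3\|\psi_{xx}\|\big).
\end{align*}
Integrating these in turn over $[t_1,t]$, we find
\be\label{H1}
\|W(t)\|_{H^1}+\|\theta(t)\|_\infty+\int_{t_1}^t\|W_t\|^2\le C .
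\ee
In particular $\int_0^T\|(\psi_x,\zeta_x)\|^2\le C\int_0^TD\le C$.

The dissipation of $\phi_x$ comes from the usual Kawashima cross term:
\[
\frac d{dt}\int\big(\tfrac\mu2g_x^2-\psi g_x\big)=\int(g_xn_t+\psi_xg_t),\qquad g_t=\psi_x/v+O(\Omega^{1/2}|W|+J).
\]
By \eqref{n} and \eqref{Jbound}, the right side is at most
\[
-c\|g_x\|^2+C\big(\|(\psi_x,\zeta_x)\|^2+\|\Omega^{1/2}W\|^2+\tau^{-2}\big).
\]
Since $|\phi_x|\le C(|g_x|+\Omega^{1/2}|W|)$, we conclude that $\int_0^T\|Y\|^2\le C$. We have proved the following.

\begin{proposition}[Nonlinear damping]\label{p:damp}
There is $N_*$, depending only on $M,\cK,\gamma,\mu,\kappa$, with the following property. For every $N$ and every $\eps\le\eps_0(N)$, conditions \eqref{data} and \eqref{HN} imply $(\mathrm H_{N_*})$ and \eqref{H1} on $[0,T]$.
\end{proposition}

\subsection{Asymptotic stability}\label{s:stab}

We can now state the main result. Note that $\bar Z(\cdot,0)$ depends only on the Riemann solution and on $t_0$, since the shifts vanish initially.

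\begin{theorem}[Nonlinear stability]\label{main}
Let $\gamma>1$, $\mu,\kappa>0$ and $M\ge1$, and let $\cK\subset\{v>0,\ \theta>0\}$ be compact. There exist $\eps_0,C>0$ such that the following holds. Consider any Riemann solution with states \eqref{states} in $\cK$. Let $\delta$ be its largest shock strength, with $\delta=0$ if it has no shock. Let $t_0$ be such that
\[
\eps=t_0^{-1/8}+\delta^{1/4}\le\eps_0 ,
\]
and let $\bar Z$ be the composite wave \eqref{composite}--\eqref{shift}. If
\[
\|Z_0-\bar Z(\cdot,0)\|_{H^1}\le M,\qquad v_0,\theta_0\ge M^{-1},
\]
then \eqref{NS} has a unique global strong solution $Z$ with datum $Z_0$. For all $t\ge0$,
\[
C^{-1}\le v,\theta\le C,\qquad\|(Z-\bar Z)(t)\|_{H^1}\le C,\qquad \|(Z-\bar Z)(t)\|^2\le C\big(\|Z_0-\bar Z(\cdot,0)\|^2+\eps\big).
\]
Moreover,
\[
\sup_{x\in\R}|(Z-\bar Z)(x,t)|+\sum_i|\dot X_i(t)|\ \longrightarrow\ 0\qquad\text{as }t\to\infty .
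\]
\end{theorem}

\begin{proof}
By the classical local theory \cite{AKM}, there is a unique solution in the class of Section~\ref{s:prelim}. It continues as long as $\|W\|_{H^1}$, $1/v$ and $1/\theta$ remain bounded. Enlarge $N_*$ so that $(\mathrm H_{N_*})$ holds at $T=0$, and take $N=2N_*$ and $\eps_0=\eps_0(N)$. By Proposition~\ref{p:damp} and continuity in $T$, the solution is global and $(\mathrm H_{N_*})$ holds for all $T$. The $L^2$ bound is then Proposition~\ref{p:ent}.

By \eqref{H1} and interpolation, $t\mapsto W(t)$ is uniformly continuous with values in $L^\infty$. Also $\int_0^\infty\|W\|_\infty^4\le C\int_0^\infty\|W_x\|^2<\infty$. Hence $\|W(t)\|_\infty\to0$, and $\dot X_i\to0$ by \eqref{shift}.
\end{proof}

When all waves are weak, the condition on $t_0$ disappears. Indeed, for fixed $t_0$, the initial profiles of ages $1$ and $t_0$ are at $H^1$ distance tending to zero with the total strength. Applying Theorem~\ref{main} with $M+1$ thus recovers the large-time convergence proved in \cite{HLM,HW,KVW}, and extends that of \cite{KVW} to large perturbations.

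The theorem also gives a zero-dissipation limit that is uniform in time. Suppose there is no shock, and take $Z_0=\bar Z(\cdot,0)$ with $t_0=\nu^{-1/2}$. Then $\sup_t\|W\|_\infty\le C\eps^{1/4}\to0$ as $\nu\to0$. The function $Z^\nu(x,t)=Z(x/\nu,t/\nu)$ solves \eqref{NS} with coefficients $\nu\mu,\nu\kappa$. Its contact layer has width $(\nu(t+\sqrt\nu))^{1/2}$, and the smoothed rarefactions converge uniformly to the centered ones as $\tau\to\infty$ \cite{MN}. This gives the following counterpart of \cite{Ma} on unbounded time intervals.

\begin{corollary}
For every Riemann solution without shock or vacuum, of any strength, there are global solutions $Z^\nu$ of \eqref{NS} with coefficients $\nu\mu,\nu\kappa$ that converge to it as $\nu\to0$, uniformly on $\{t\ge\alpha,\ |x|\ge\alpha\sqrt t\}$ for each $\alpha>0$.
\end{corollary}

\section{The case of weak shocks}\label{s:shock}

It remains to estimate the quantity $\cS$ of \eqref{S}. The weight $A$, the shifts and the Poincar\'e inequality below come from \cite{KV,KVW}; see \cite{HKK} for two shocks in the barotropic case. We take the variation of $A$ to be $\delta_i^{3/4}$, which is much smaller than $\delta_i^{1/2}$. Through \eqref{cubic}, this is what allows large perturbations.

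Write $W=\psi r_i+W_i^\perp$. On $I_i$ we have $|\bar Z-z_i^*|\lesssim\delta_i+\tau^{-1}$. Off $I_i$ we have $\delta_i^{-1/4}\varrho_i\lesssim\tau^{-3/2}$, and $\int_{\R\setminus I_i}\varrho_i\lesssim\tau^{-1}$. Combine these facts with \eqref{cubic} and $|\dot X_i|\lN\delta_i^{1/2}$. At a cost $O_N(\cN)$, in the contribution of shock $i$ to $\cS$ we may then keep only the lowest order in $W$, freeze the coefficients at $z_i^*$, and replace $c_i+\dot X_i$ by $\lambda_i$, $Z^i_x$ by $-\varrho_ir_i$, and the undifferentiated $A$ by $1$.

To second order, $\eta=\frac12(\psi^2+\pi^2/\lambda_i^2+\theta_i^*\sigma^2/c_p)$. The first integral in \eqref{S} therefore contributes
\[
-\frac{|\lambda_i|}2\,\delta_i^{-1/4}\int\varrho_i\Big[\Big(\psi-\frac\pi{\lambda_i}\Big)^2+\frac{\theta_i^*}{c_p}\sigma^2\Big]\ \le\ -c\,\delta_i^{-1/4}\int\varrho_i|W_i^\perp|^2 ,
\]
where $\pi$ and $\sigma$ stand for their linear parts. The inequality holds because the common kernel of the two linear forms is $\R r_i$.

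On $W=\psi r_i$ we have $\pi=\lambda_i\psi$, $\phi=-\psi/\lambda_i$ and $\sigma=0$. Hence, to lowest order,
\[
\Pi=\beta_i\psi^2+O(|W_i^\perp||W|),\qquad \Xi_i=-\varrho_i\big(2\psi+O(|W_i^\perp|)\big).
\]
Let $\Var_i$ denote variance for the probability measure $dy_i=\varrho_i\,dx/\delta_i$, so that $\int\varrho_i\psi^2=\delta_i(\Var_i\psi+\bar\psi_i^2)$. By \eqref{shift},
\be\label{S1}
\cS\le\sum_i\Big[\beta_i\delta_i(\Var_i\psi-\bar\psi_i^2)-c\,\delta_i^{-1/4}\!\int\varrho_i|W_i^\perp|^2+C\!\int\varrho_i|W_i^\perp|(|W|+|\bar\psi_i|)\Big]+C_N\cN .
\ee

We claim that
\be\label{S2}
\sum_i\tfrac54\beta_i\delta_i\Var_i\psi\ \le\ \tfrac34D+C\sum_i\int\varrho_i|W_i^\perp||W|+C_N\cN .
\ee
Fix a small $c_1>0$ depending only on $\cK,\gamma,\mu,\kappa$. If $\|W\|_\infty\ge c_1$, then $1\lN\|Y\|$. The left side of \eqref{S2} is then $O_N(\delta^2)=O_N(\cN)$.

If $\|W\|_\infty<c_1$, we use the inequality \cite{KV}
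\[
\int_0^1\Big(\xi-\int_0^1\xi\Big)^2\le\frac12\int_0^1r(1-r)\,\xi'(r)^2dr ,
\]
which follows by expansion in Legendre polynomials. Apply it in the variable $y_i$ to the restriction of $\xi=\psi$ or $\xi=\zeta$ to $I_i$, extended continuously by a constant. This extension changes $\delta_i\Var_i\xi$ by $O(\tau^{-1}\|W\|_\infty^2)$. By \eqref{shock2},
\[
\int_{I_i}\xi_x^2\,dx\ \ge\ (1-C\delta)\frac{\beta_i\delta_i}{\nu_i}\Var_i\xi-C_N\cN .
\]
On $I_i$, the coefficients of $D$ are within a factor $1+O(c_1+\eps)$ of $\mu/v_i^*$ and $\kappa/(v_i^*\theta_i^*)$. Furthermore,
\[
\delta_i\Var_i\zeta\ge\Big(\frac{p_*}{c_v\lambda_i}\Big)^2\delta_i\Var_i\psi-C\int\varrho_i|W_i^\perp||W|,\qquad
\frac\mu{v_i^*}+\frac\kappa{v_i^*\theta_i^*}\Big(\frac{p_*}{c_v\lambda_i}\Big)^2=2\nu_i .
\]
So the part of $D$ on $I_i$ controls $(2-O(c_1+\eps))\beta_i\delta_i\Var_i\psi$, up to the errors allowed in \eqref{S2}. The zones $I_\pm$ are disjoint and $\frac34\cdot2>\frac54$, which proves \eqref{S2}.

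Insert \eqref{S2} in \eqref{S1}. The terms in $\psi$ alone sum to at most $-\frac14\sum_i\beta_i\int\varrho_i\psi^2$. The mixed terms are absorbed by Young's inequality, since $\delta_i^{-1/4}$ is large. This yields the estimate used in Section~\ref{s:ent} and completes the proof of Theorem~\ref{main}.

\begin{lemma}\label{l:shock}
Under \eqref{HN}, for $\eps\le\eps_0(N)$, we have $\cS\le\frac34D-c\int\varrho|W|^2+C_N\cN$.
\end{lemma}

\section{Discussion}\label{s:disc}

For roll waves, the gauge of \cite{RZ} solves a first-order equation, and it is bounded because a periodic coefficient has zero mean. A contact wave has a mode that stays in the layer rather than crossing it, so the corresponding equation is of second order. The role of the zero-mean condition is taken by the positivity of $k_0$, which reflects the comparison principle for the nonlinear heat equation. In both cases the condition holds at every amplitude. The gauge estimates of Section~\ref{s:linear} use little that is special to an ideal gas, and it would be natural to try them for general equations of state and for the Boltzmann equation.

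Two restrictions remain in Theorem~\ref{main}. First, shocks must be weak, because the inequality \eqref{S2} rests on the Burgers approximation \eqref{shock2}. Second, the initial age $t_0$ must be large. Some such condition is natural in a stability statement for strong waves, since $\bar Z$ solves \eqref{NS} only up to $O(\tau^{-1})$. Our threshold, however, depends on $M$. We therefore do not prove convergence for every datum with given end states. In particular, a large temperature jump concentrated initially on a layer of unit width is not covered. That problem seems to require showing that acoustic waves of order one cannot remain trapped in the thermal layer and draw energy from it, and we leave it open.

\end{document}
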